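\documentclass[10pt]{amsart}
\usepackage[margin=1.19in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Ksst}{K_0^{\mathrm{sst}}}
\newcommand{\Ktop}{K^0_{\mathrm{top}}}

\title{On deformation types of projective bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

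\setcounter{section}{-1}

\section{Introduction}

\subsection{Statement of the main results}
There are two natural equivalence relations on compact K\"ahler manifolds. \emph{K\"ahler deformation equivalence} is generated by the relation of being two fibers of a smooth proper holomorphic family, over a connected base, all of whose fibers are K\"ahler. Its classes are called \emph{deformation types} below. We call $X$ and $X'$ \emph{symplectically deformation equivalent} if some diffeomorphism $X\to X'$ pulls back a K\"ahler form of $X'$ to a form that is joined to a K\"ahler form of $X$ by a path of symplectic forms.

The first relation implies the second. For algebraic surfaces the converse holds up to finite ambiguity. We show that this finiteness fails in every complex dimension at least four.

\begin{thm}[=Theorem \ref{main}]\label{t:a}
For every $m\geq 4$ there are simply connected smooth complex projective varieties $X_1,X_2,\dotsc$ of dimension $m$ with the following properties.
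\begin{enumerate}
\item All $X_i$ are symplectically deformation equivalent. Any finitely many of them are even symplectomorphic, for suitable K\"ahler forms with integral classes.
\item No two of them are K\"ahler deformation equivalent.
\end{enumerate}
If $m\geq 20$, the $X_i$ can be taken to be rational.
\end{thm}

The fourfolds are $\Pp^1$-bundles $\Pp(V_i)$ over one rigid Calabi--Yau threefold $Y$. The bundles $V_i$ are topologically trivial, so symplectically each $X_i$ is $Y\times\Pp^1$. The cycle $K_{X_i}^2$ is homologous to zero, and its Abel--Jacobi image separates the deformation types.

The second result classifies vector bundles of large rank up to deformation. Its existence part supplies the rational examples. Let $\Ksst(B)$ be the Grothendieck group of a variety $B$ modulo algebraic equivalence.

\begin{thm}[=Theorem \ref{bundles}]\label{t:b}
Let $B$ be a smooth connected projective variety of dimension $n$, and let $r\geq 2n$. Then $V\mapsto[V]$ is a bijection from the deformation classes of rank $r$ vector bundles on $B$ to the elements of rank $r$ in $\Ksst(B)$.
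\end{thm}

For example, on a projective space, a flag variety or a smooth projective toric variety of dimension $n$, two bundles of the same rank $r\geq 2n$ are deformation equivalent if and only if they have the same Chern classes.

\subsection{Motivations}
Several theorems bound the number of deformation types in terms of topological data. By Friedman and Morgan \cite{FM}, a smooth four-manifold underlies only finitely many deformation types of algebraic surfaces. By Koll\'ar and Matsusaka \cite{KM}, smooth polarized varieties $(X,L)$ of dimension $m$ with given $L^m$ and $K_X\cdot L^{m-1}$ form a bounded family. Hence a fixed symplectic form with integral class is K\"ahler for only finitely many deformation types. Theorem~\ref{t:a} shows that this finite number is unbounded as the form varies in one symplectic deformation class.

In dimension at least three, the diffeomorphism type is known to be too coarse. Ruan \cite{Ru} separated diffeomorphic threefolds by counting rational curves. Schreieder and Tasin \cite{ST} found infinitely many algebraic structures with different Chern numbers on one smooth manifold. These invariants are all symplectic, which leaves the question of whether the symplectic deformation class restores finiteness. The surfaces of Manetti \cite{Ma}, which Catanese \cite{Ca} proved to be symplectomorphic, show that it does not give uniqueness. We know of no earlier example with infinitely many deformation types.

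Our construction uses the following earlier ideas. Topologically isomorphic bundles have symplectically deformation equivalent projectivizations; this is an observation of Joyce, recorded by Fan and Lee \cite{FL}. Abel--Jacobi images of quadratic relations among divisors were studied by Carlson, Clemens and Morgan \cite{CCM}. The threefold $Y$, and the use of complex multiplication near a cusp to produce cycles with small nonzero Abel--Jacobi image, are due to Schoen \cite{S1,S2}. To pass from cycles to bundles we use Ferrand's double curves \cite{Fe}. For rank two bundles with prescribed topology on threefolds, see \cite{AR,BP}.

As for Theorem~\ref{t:b}, deformations between rank two bundles on $\Pp^2$ were studied by Str\o mme \cite{St}. The group $\Ksst$ is the zeroth semi-topological $K$-group of Friedlander and Walker \cite{FW}. It follows formally that bundles with the same class in $\Ksst$ become deformation equivalent after adding a common summand. The content of the theorem is that no summand is needed once the rank reaches $2n$.

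\subsection{Discussions}
Theorem~\ref{t:a} leaves one dimension undecided.

\begin{ques}
Does a symplectic deformation class of smooth projective threefolds contain only finitely many deformation types?
\end{ques}

Our invariant uses Hodge theory on every fiber of a family. We therefore make no claim about chains of deformations that pass through non-K\"ahler manifolds.

Topological bundles are classified by their $K$-classes as soon as $r\geq n$, and we do not know whether the bound in Theorem~\ref{t:b} is sharp.

\begin{ques}
Does Theorem~\ref{t:b} hold for $n\leq r<2n$?
\end{ques}

\section{Two kinds of deformations}

We work over $\C$. For a vector bundle $V$ of rank $r$ on a smooth projective variety $B$, let $\pi:\Pp(V)\to B$ be the bundle of lines in $V$, and put $\xi=c_1(\sO(1))$. Pullbacks by $\pi$ are usually omitted. In the Chow ring,
\begin{equation}\label{relation}
\xi^r=-\sum_{i=1}^r c_i(V)\,\xi^{r-i},\qquad c_1(\Pp(V))=r\xi+c_1(V)+c_1(B).
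\end{equation}

\subsection{Symplectic forms on projective bundles}
The K\"ahler forms on a complex manifold form a convex set, so their choice does not affect symplectic deformation equivalence. We need Joyce's observation in the following form.

\begin{lem}\label{symp}
Let $V$ be a topologically trivial holomorphic bundle of rank $r$ on $B$, and let $\omega$ be a K\"ahler form on $B$. For all sufficiently large $t$, there is a K\"ahler form of class $t[\omega]+\xi$ on $\Pp(V)$ for which $\Pp(V)$ is symplectomorphic to $(B\times\Pp^{r-1},\,t\omega+\omega_{FS})$.
\end{lem}

\begin{proof}
Choose a Hermitian metric on $V$ and a smooth unitary trivialization. A unitary connection $A$ on $V$ induces a connection on $\sO(-1)\subset\pi^*V$ by orthogonal projection. Let $\eta_A$ be the Chern form of the dual connection. It is closed, represents $\xi$, and restricts to the Fubini--Study form on each fiber.

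Let $A_s$, $s\in[0,1]$, be the segment from the trivial connection to the Chern connection. By compactness, for $t\gg0$ the cohomologous forms $t\omega+\eta_{A_s}$ are all nondegenerate. The form at $s=0$ is the product form. The form at $s=1$ has type $(1,1)$ and is positive for $t\gg0$. Moser's theorem finishes the proof.
\end{proof}

\subsection{An Abel--Jacobi invariant}
We use Deligne cohomology as in \cite{EV}. For any complex manifold $X$, the groups $H^{2k}_{\mathcal D}(X,\Z(k))$ form a graded ring, functorial in $X$, with $H^2_{\mathcal D}(X,\Z(1))=\Pic(X)$. Omitting powers of $2\pi i$, there is an exact sequence
\begin{equation}\label{deligne}
H^{2k-1}(X,\Z)\to\mathbb H^{2k-1}(X,\Omega_X^{<k})\to H^{2k}_{\mathcal D}(X,\Z(k))\to H^{2k}(X,\Z).
\end{equation}
If $X$ is compact K\"ahler, the kernel of the last map is the complex torus
\[
J^k(X)=H^{2k-1}(X,\C)\big/\big(F^k+H^{2k-1}(X,\Z)\big),
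\]
and $\bigoplus_kJ^k(X)$ is an ideal of square zero. If $X$ is projective, the cycle class map to Deligne cohomology is a ring homomorphism. On the group $\CH^k(X)_{\hom}$ of cycles with zero integral cohomology class, it is the Abel--Jacobi map $\AJ$ \cite[\S7]{EV}.

Fix $k\geq2$, and consider the following condition on a compact K\"ahler manifold $X$:
\begin{equation}\tag{$\star_k$}
H^1(X,\sO)=H^2(X,\sO)=0,\qquad H^{k-1,k}(X)=0.
\end{equation}
It is preserved by K\"ahler deformations, and it implies $\Pic(X)=H^2(X,\Z)$.

\begin{defn}
Let $X$ satisfy $(\star_k)$, and let $x\in H^2(X,\Z)$ satisfy $x^k=0$. Define $\theta(x)\in J^k(X)$ to be the $k$-th power, in Deligne cohomology, of the line bundle with class $x$.
\end{defn}

\begin{prop}\label{invariance}
Let $X$ satisfy $(\star_k)$, and let $X'$ be K\"ahler deformation equivalent to $X$. There are a graded ring isomorphism $\phi:H^*(X,\Z)\to H^*(X',\Z)$ with $\phi(c_1(X))=c_1(X')$, and an isomorphism of complex Lie groups $\Phi:J^k(X)\to J^k(X')$, such that
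\[
\Phi(\theta(x))=\theta(\phi(x))\qquad\text{for all $x\in H^2(X,\Z)$ with $x^k=0$.}
\]
\end{prop}

\begin{proof}
Any two points of a connected complex space are joined by a chain of holomorphic discs. So we may assume that $X$ and $X'$ are fibers of a family $f:\cX\to\Delta$ over a disc. Let $\phi$ be parallel transport.

Let $\cH$ be the bundle with fibers $H^{2k-1}(X_t,\C)$, with its Gauss--Manin connection $\nabla$ and Hodge subbundles $F^p$. Condition $(\star_k)$ says that $F^{k-1}=F^k$. By Griffiths transversality \cite[Chapter 10]{Vo}, the subbundle $F^k$ is therefore flat. So $\phi$ induces an isomorphism of complex tori $\Phi$.

It remains to apply Griffiths' horizontality of normal functions. We recall the argument, since the fibers need not be algebraic. As $R^1f_*\sO=R^2f_*\sO=0$ and $\Delta$ is Stein, we have $\Pic(\cX)=H^2(\cX,\Z)=H^2(X,\Z)$. Thus $x$ extends to a line bundle on $\cX$. Its $k$-th power in Deligne cohomology maps to zero in $H^{2k}(\cX,\Z)$. By \eqref{deligne}, it lifts to $\mathbb H^{2k-1}(\cX,\Omega_{\cX}^{<k})$. A lift defines a holomorphic section $\nu$ of
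\[
R^{2k-1}f_*\Omega_{\cX/\Delta}^{<k}=\cH/F^k,
\]
and $\nu(t)$ represents $\theta(x_t)$, where $x_t$ is the transport of $x$. The section $\nu$ is killed by the connecting map of
\[
0\to f^*\Omega^1_\Delta\otimes\Omega_{\cX/\Delta}^{<k-1}[-1]\to\Omega_{\cX}^{<k}\to\Omega_{\cX/\Delta}^{<k}\to0 .
\]
This connecting map is the map $\cH/F^k\to\Omega^1_\Delta\otimes\cH/F^{k-1}$ induced by $\nabla$. Since $F^{k-1}=F^k$, it follows that $\nu$ is a flat section of $\cH/F^k$, as required.
\end{proof}

The isomorphism $\Phi$ depends on the deformation. The next lemma shows that this ambiguity does no harm.

\begin{lem}\label{orbits}
An infinite subgroup $G$ of a complex torus $J$ meets infinitely many orbits of the group of complex Lie group automorphisms of $J$.
\end{lem}

\begin{proof}
If $G$ is torsion, the orders of its elements are unbounded, because each $J[N]$ is finite. Otherwise choose $g\in G$ of infinite order. The group $M=\operatorname{End}(J)\,g$ is finitely generated of positive rank. If an automorphism sends $ag$ to $bg$, for integers $a,b\geq1$, then $aM=bM$. Reducing modulo torsion gives $a=b$.
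\end{proof}

\section{Bundles on a rigid Calabi--Yau threefold}\label{s:2}

\subsection{The threefold and its cycles}
Let $S\to\Pp^1$ be the elliptic modular surface of level $3$, that is, the Hesse pencil. It is a rational elliptic surface with four singular fibers, all of type $I_3$. The fiber product $S\times_{\Pp^1}S$ has $36$ nodes. By \cite{S2}, it has a projective small resolution $Y$, and
\[
\pi_1(Y)=1,\qquad K_Y\cong\sO_Y,\qquad h^{0,1}(Y)=h^{0,2}(Y)=h^{1,2}(Y)=0.
\]
We keep this $Y$ from now on, together with a nonzero holomorphic three-form $\Omega$. Integration of $\Omega$ identifies $J^2(Y)$ with $\C/\Lambda$, where $\Lambda$ is the lattice of periods. If a $1$-cycle is the boundary of a topological $3$-chain $T$, its Abel--Jacobi image is $\int_T\Omega$ modulo $\Lambda$.

The following is essentially contained in \cite{S1}. We give a short direct proof.

\begin{prop}\label{cycles}
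The image of $\AJ:\CH^2(Y)_{\hom}\to J^2(Y)$ is infinite.
\end{prop}

\begin{proof}
For $w$ in the upper half-plane, let $E_w=\C/(\Z+\Z w)$. The union of the smooth fibers of $Y\to\Pp^1$ is the quotient of the family $\{E_w\times E_w\}$ by $\Gamma(3)$. On this family,
\[
\Omega=g(w)\,dw\wedge dz_1\wedge dz_2,
\]
where $g$ is a nonzero holomorphic function with $g(w+3)=g(w)$. Since $\Omega$ is square integrable on $Y$, the function $|g(w)|^2(\operatorname{Im}w)^2$ is integrable over $\{0<\operatorname{Re}w<3,\ \operatorname{Im}w>1\}$. Hence only positive powers of $e^{2\pi iw/3}$ occur in the Fourier series of $g$, and
\begin{equation}\label{decay}
g(iy)=A\,e^{-cy}(1+o(1))\quad\text{as }y\to\infty,\qquad A\neq0,\ c>0.
\end{equation}

For an integer $d\geq1$, put $\tau_d=i\sqrt d$. Multiplication by $\tau_d$ is an endomorphism of $E_{\tau_d}$. Let $Z_d$ be the graph of $\tau_d$ minus the graph of $-\tau_d$, viewed as an algebraic $1$-cycle on $Y$. Set
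\[
\gamma_d=Z_d-2Z_{d+1}+Z_{d+2}.
\]

Identify each $E_w$ with $\R^2/\Z^2$ by writing $z=x+wy$. Multiplication by $\tau_d$ becomes the map $M_d(x,y)=(-d\cdot y,\,x)$. The graph of $M_d$ minus the graph of $-M_d$ is a topological $2$-cycle $Z_d(w)$ in every fiber $E_w\times E_w$, and $Z_d(\tau_d)=Z_d$. On the two graphs we have $z_1=x+wy$ and $z_2=\pm(wx-d\cdot y)$. Therefore
\begin{equation}\label{period}
\int_{Z_d(w)}dz_1\wedge dz_2=-2(w^2+d).
\end{equation}

In $H_2(E_w\times E_w,\Z)=\bigwedge^2(\Z^2\oplus\Z^2)$, the graph of a matrix $M$ has class $(e_1,Me_1)\wedge(e_2,Me_2)$. Subtracting the graph of $-M$ leaves twice the part that is linear in $M$. So the class of $Z_d(w)$ is an affine function of $d$. In particular, $Z_d(i)-2Z_{d+1}(i)+Z_{d+2}(i)$ bounds an integral $3$-chain in the fiber $E_i\times E_i$. The integral of $\Omega$ over that chain is zero.

Add to it, with coefficients $1,-2,1$, the chains swept out by $Z_{d+j}(w)$ for $j=0,1,2$, as $w$ runs along the imaginary axis from $i$ to $\tau_{d+j}$. The result has boundary $\gamma_d$. Thus $\gamma_d\in\CH^2(Y)_{\hom}$. By \eqref{period}, the point $\AJ(\gamma_d)$ is represented by
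\[
\epsilon_d=-2\big(I(d)-2I(d+1)+I(d+2)\big),\qquad\text{where}\quad I(s)=\int_i^{i\sqrt s}(w^2+s)\,g(w)\,dw .
\]
The integrand vanishes at the upper endpoint, so $I'(s)=\int_i^{i\sqrt s}g(w)\,dw$ and $I''(s)=i\,g(i\sqrt s)/(2\sqrt s)$. Moreover,
\[
\epsilon_d=-2\int_0^1\!\!\int_0^1I''(d+u+v)\,du\,dv .
\]
By \eqref{decay}, the function $I''(s)/(iA)$ tends to zero and has positive real part for large $s$. Hence $\epsilon_d\to0$, and $\epsilon_d\neq0$ for large $d$. As $\Lambda$ is discrete, the $\epsilon_d$ represent infinitely many points of $\C/\Lambda$.
\end{proof}

\subsection{Topologically trivial bundles of rank two}
Fix a very ample bundle $\sO_Y(1)$ with class $H$. We first move a given cycle to a smooth curve, following Kleiman \cite{Kl}.

\begin{lem}\label{smoothing}
For every $\gamma\in\CH^2(Y)$ there are an integer $k$ and two disjoint smooth curves $C',C''\subset Y$, possibly disconnected or empty, with
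\[
[C']=[C'']=\gamma+kH^2\ \text{ in }\CH^2(Y),\qquad\chi(\sO_{C'})=\chi(\sO_{C''}).
\]
\end{lem}

\begin{proof}
Write $\gamma=\sum n_i[C_i]$ and put $\kappa=-\sum n_i[\sO_{C_i}]\in K_0(Y)$. This class and all its twists have rank zero, $c_1=0$ and $c_2=\gamma$. Write $\kappa=[E]-[F]$ for vector bundles $E$ and $F$, and choose an exact sequence $0\to F'\to\sO(-e)^N\to F\to0$ with $N\geq2$. For $b\gg0$, the rank $N$ bundle $E_1=(E\oplus F')(e+b)$ is globally generated. Its class is $\kappa(e+b)+N[\sO(b)]$, so $c_2(E_1)=\gamma+kH^2$ with $k=\binom N2b^2$.

The locus where $N-1$ general sections of $E_1$ are dependent has codimension two and class $c_2(E_1)$. It is smooth, because the next degeneracy locus has codimension six. Two general such curves are disjoint by Kleiman's transversality theorem. They have the same Euler characteristic by generic flatness.
\end{proof}

\begin{prop}\label{ranktwo}
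For every $\gamma\in\CH^2(Y)_{\hom}$ there is a topologically trivial algebraic vector bundle $V_\gamma$ of rank two on $Y$ with $\det V_\gamma\cong\sO_Y$ and $c_2(V_\gamma)=4\gamma$ in $\CH^2(Y)$.
\end{prop}

\begin{proof}
\emph{Step 1: a double curve.} Take $k,C',C''$ from Lemma~\ref{smoothing}. Let $a$ be a large multiple of $24$. Then $l=a^2/2-2k$ is positive and even. Let $C$ be the disjoint union of $C'$, $C''$ and $l$ general complete intersections of two members of $|H|$. Then
\begin{equation}\label{classC}
2[C]=4\gamma+a^2H^2,\qquad\chi(\sO_C)\equiv0\pmod2 .
\end{equation}

Let $N_C$ be the normal bundle, so that $\det N_C=\omega_C$, and put $L=\omega_C(2a)$. The rank two bundle $N_C\otimes L$ is globally generated. On $C'\cup C''$ this holds because $a$ is large, and on the other components the bundle is $\sO(2a+3)^{\oplus2}$. A general section vanishes nowhere and gives a surjection $N_C^\vee\to L$. Define $Z\subset Y$ by
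\[
I_Z=\ker(I_C\to N_C^\vee\to L).
\]
Locally $I_Z=(u^2,v)$, where $I_C=(u,v)$. So $Z$ is a local complete intersection with $[Z]=2[C]$, and there is an exact sequence
\begin{equation}\label{ribbon}
0\to L\to\sO_Z\to\sO_C\to0 .
\end{equation}
The bundle $N_Z^\vee|_C=I_Z/I_ZI_C$ has the subbundle $I_C^2/I_ZI_C\cong L^2$, with quotient $I_Z/I_C^2\cong\omega_C^{-1}\otimes L^{-1}$. Hence $\det N_Z|_C\cong\sO_C(-2a)$. Since $H^1(C,L)=0$, the restriction $\Pic(Z)\to\Pic(C)$ is injective. Therefore $\det N_Z\cong\sO_Z(-2a)$.

\emph{Step 2: the bundle.} We use the Serre correspondence \cite{Ar}: a local complete intersection $Z$ of codimension two with $\det N_Z\cong M|_Z$, where $M$ is a line bundle with $H^2(Y,M^{-1})=0$, is the zero scheme of a section of a rank two bundle with determinant $M$. By Kodaira vanishing this applies to $M=\sO(-2a)$. Twisting by $\sO(a)$ gives a bundle $V$ and an exact sequence
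\begin{equation}\label{serre}
0\to\sO(a)\to V\to I_Z(-a)\to0 .
\end{equation}
Its determinant is trivial, and $c_2(V)=[Z]-a^2H^2=4\gamma$ by \eqref{classC}.

\emph{Step 3: a parity computation.} By \eqref{serre} and Kodaira vanishing,
\[
h^0(V)=\chi(\sO_Y(a))=\frac{a^3H^3}{6}+\frac{a\,c_2(Y)\cdot H}{12},
\]
which is even because $24\mid a$. Using also Serre duality and \eqref{ribbon}, we get
\[
h^2(V)=h^1(V)=h^1(I_Z(-a))=h^0(\sO_Z(-a))=h^0(\omega_C(a))=a\deg C-\chi(\sO_C).
\]
This is even by \eqref{classC}.

\emph{Step 4: topological triviality.} Regard $V$ as a bundle with structure group $SU(2)=Sp(1)$. The first obstruction to trivializing it is $c_2(V)=0\in H^4(Y,\Z)$. The second lies in $H^5(Y,\Z/2)\cong H_1(Y,\Z/2)=0$. So $V$ is the pullback of an $Sp(1)$-bundle $V_0$ on $S^6$, under the map that collapses the complement of a ball. Such bundles are classified by
\[
\pi_5(Sp(1))\cong\pi_5(Sp)\cong\widetilde{KSp}(S^6)\cong\Z/2 .
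\]
The spin structure of $Y$ gives a Gysin homomorphism $\alpha:KSp(Y)=KO^4(Y)\to KO^{-2}(\mathrm{pt})=\Z/2$. Its composite with $\widetilde{KSp}(S^6)\to KSp(Y)$ is the suspension isomorphism. Hence $V_0$ is trivial if $\alpha(V)=\alpha(\sO^2)$.

Atiyah and Rees \cite[\S4]{AR} deduce the following from the mod $2$ index theorem. For a holomorphic symplectic bundle $W$ on a compact complex threefold with spin structure $K^{1/2}$,
\[
\alpha(W)=h^0(W\otimes K^{1/2})+h^2(W\otimes K^{1/2})\pmod2 .
\]
On $Y$ we have $K^{1/2}=\sO_Y$. So $\alpha(\sO^2)=0$, and $\alpha(V)=0$ by Step 3. We take $V_\gamma=V$.
\end{proof}

\section{Deformation classes of vector bundles}

\subsection{Statement}
In this section, $B$ is a smooth connected projective variety of dimension $n\geq1$.

\begin{defn}
\emph{Deformation equivalence} of vector bundles on $B$, written $V\sim W$, is generated by the relations $\mathcal E_s\sim\mathcal E_t$, where $\mathcal E$ is a vector bundle on $B\times T$ and $s,t$ are points of a smooth connected affine curve $T$. The group $\Ksst(B)$ is the quotient of $K_0(B)$ by the subgroup generated by the differences $[V]-[W]$ with $V\sim W$.
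\end{defn}

Any two points of an irreducible variety lie on an irreducible curve. So all members of a family of bundles over an irreducible base are deformation equivalent.

\begin{thm}\label{bundles}
Let $r\geq2n$.
\begin{enumerate}
\item Every element of rank $r$ in $K_0(B)$ is the class of a vector bundle.
\item Two vector bundles of rank $r$ are deformation equivalent if and only if they have the same class in $\Ksst(B)$.
\end{enumerate}
\end{thm}

\begin{cor}
Suppose that $B$ has a paving by affine spaces, and let $r\geq2n$. Every topological complex vector bundle of rank $r$ on $B$ has an algebraic structure. Two algebraic bundles of rank $r$ with the same Chern classes in cohomology are deformation equivalent, and so are their projectivizations.
\end{cor}

\begin{proof}
For such $B$, the map $K_0(B)\to\Ktop(B)$ is an isomorphism of free abelian groups, and the Chern character is injective. A topological bundle of rank at least $n$ is determined by its class in $\Ktop(B)$. Now apply Theorem~\ref{bundles}.
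\end{proof}

\subsection{Proof of Theorem \ref{bundles}}
The relation $\sim$ is compatible with direct sums and with twists by line bundles. We use three standard facts.
\begin{itemize}
\item[(a)] If $0\to E'\to E\to E''\to0$ is an exact sequence of bundles, then $E\sim E'\oplus E''$. Indeed, the extension class can be scaled to zero.
\item[(b)] For fixed $E$ and $k$, all quotients of $E$ by subbundles isomorphic to $\sO^k$ are deformation equivalent. They form a family over an open subset of the vector space $H^0(E)^k$.
\item[(c)] Let $U$ be a finite-dimensional space of sections that generates $E$. If $\operatorname{rk}E\geq n+k$, then $k$ general elements of $U$ span a subbundle $\sO^k\subset E$. If $\operatorname{rk}E=n$, then $2n$ general elements of $U$ generate $E$. In both cases the degeneracy locus has codimension greater than $n$.
\end{itemize}

For a globally generated bundle $E$ of rank $e\geq n$, let $E^\flat$ denote a quotient of $E$ by a trivial subbundle of rank $e-n$. It exists by (c), and its deformation class is well defined by (b).

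\begin{lem}\label{flat}
Let $\mathcal E$ be a globally generated bundle of rank $e\geq n$ on $B\times T$, where $T$ is a smooth connected affine curve. Then $(\mathcal E_s)^\flat\sim(\mathcal E_t)^\flat$ for all $s,t\in T$.
\end{lem}

\begin{proof}
Choose a finite-dimensional space of sections that generates $\mathcal E$. By (c), $e-n$ general elements of it are independent at every point of $B\times\{s,t\}$. Since $B$ is proper, they are independent on $B\times T'$ for some open subset $T'\subset T$ containing $s$ and $t$. The quotient bundle on $B\times T'$ is the required family.
\end{proof}

Let $F$ be a globally generated bundle of rank at least $n$, and fix a choice of $F^\flat$. By (c), the images of $2n$ general sections of $F$ generate $F^\flat$. This defines a bundle $F^\perp$ of rank $n$ by
\begin{equation}\label{perp}
0\to F^\perp\to\sO^{2n}\to F^\flat\to0 .
\end{equation}
The next lemma recovers the deformation class of $E$ from that of $(E\oplus F)^\flat$.

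\begin{lem}\label{cancel}
For every globally generated bundle $E$ of rank $r\geq2n$,
\[
E\sim(E\oplus F)^\flat\oplus F^\perp\oplus\sO^{r-2n}.
\]
\end{lem}

\begin{proof}
Fix a choice of $E^\flat$. The space $H^0(E)\oplus\C^{2n}$ generates $E^\flat\oplus\sO^{2n}$, and hence also its rank $2n$ quotient $E^\flat\oplus F^\flat$. By (c), $n$ general elements of this space are everywhere independent in the quotient. Put
\[
P=(E^\flat\oplus\sO^{2n})/\sO^n,\qquad Q=(E^\flat\oplus F^\flat)/\sO^n .
\]
These are vector bundles, and \eqref{perp} gives an exact sequence $0\to F^\perp\to P\to Q\to0$.

By (b), we have $P\sim E^\flat\oplus\sO^n$. The $n$ chosen sections of $E^\flat\oplus F^\flat$ lift to $E\oplus F$. Hence $Q$ is a rank $n$ quotient of $E\oplus F$ by a trivial subbundle, that is, a choice of $(E\oplus F)^\flat$. Using (a) twice, we obtain
\[
E\sim E^\flat\oplus\sO^{r-n}\sim P\oplus\sO^{r-2n}\sim Q\oplus F^\perp\oplus\sO^{r-2n}.\qedhere
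\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{bundles}]
Both assertions are unaffected by twisting with a line bundle.

(1) Write the given class as $[E]-[F]$, where $E$ and $F$ have ranks at least $n$. After a twist, both are globally generated. By \eqref{perp},
\[
[E]-[F]=[E^\flat]-[F^\flat]+r[\sO]=[E^\flat\oplus F^\perp\oplus\sO^{r-2n}].
\]

(2) One direction holds by definition. For the other, (a) shows that $\Ksst(B)$ is the group completion of the monoid of deformation classes. So if $V$ and $W$ have the same class, then $V\oplus F\sim W\oplus F$ for some bundle $F$, which we may take of rank at least $n$. This equivalence involves finitely many families over affine curves. After one sufficiently positive twist, all of these families are globally generated, and so are $V$, $W$ and $F$. Lemma~\ref{flat} gives $(V\oplus F)^\flat\sim(W\oplus F)^\flat$. Applying Lemma~\ref{cancel} to $V$ and to $W$, with the same $F^\perp$, gives $V\sim W$.
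\end{proof}

\section{Deformation types of projective bundles}

Let $Y$ be the threefold of Section~\ref{s:2}. Embed it in $\Pp^7$ by a general projection, and let $R$ be the blow-up of $\Pp^7$ along $Y$. The following is the precise form of Theorem~\ref{t:a}.

\begin{thm}\label{main}
Let either $B=Y$ and $r\geq2$, or $B=R$ and $r\geq14$. There are vector bundles $V_1,V_2,\dotsc$ of rank $r$ on $B$ such that the varieties $X_i=\Pp(V_i)$ have the following properties.
\begin{enumerate}
\item Let $\omega$ be a K\"ahler form on $B$. For each $i$ and all sufficiently large $t$, the variety $X_i$ has a K\"ahler form for which it is symplectomorphic to $(B\times\Pp^{r-1},\,t\omega+\omega_{FS})$.
\item No two of the $X_i$ are K\"ahler deformation equivalent.
\end{enumerate}
\end{thm}

The $X_i$ are simply connected. In the first case they have dimension $r+2\geq4$. In the second they are rational of dimension $r+6\geq20$. Taking $[\omega]$ integral and one large integer $t$ for finitely many indices gives Theorem~\ref{t:a}.

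All $V_i$ will be topologically trivial, so (1) follows from Lemma~\ref{symp}. The rest of the section proves (2).

Let $V$ be any topologically trivial algebraic bundle of rank $r$ on $B$, and put $X=\Pp(V)$. By the projective bundle and blow-up formulas, $H^1(X,\sO)=H^2(X,\sO)=0$, and the odd rational cohomology of $X$ is a sum of Tate twists of $H^3(Y)$. So only Hodge types $(p,q)$ with $|p-q|=3$ occur in odd degree, and $X$ satisfies $(\star_r)$. The projective bundle formula also gives an isomorphism of complex tori
\[
J:=\bigoplus_{i=1}^rJ^i(B)\xrightarrow{\ \sim\ }J^r(X),\qquad(u_i)\mapsto\sum_iu_i\,\xi^{r-i},
\]
whose source does not depend on $V$. The Chern classes of $V$ vanish in integral cohomology, so $\xi^r=0$ in $H^{2r}(X,\Z)$. By \eqref{relation}, the class $\theta(\xi)$ corresponds to
\[
\Theta(V):=-\big(\AJ(c_1(V)),\dotsc,\AJ(c_r(V))\big)\in J .
\]

\begin{lem}\label{compare}
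Let $V$ and $V'$ be topologically trivial of rank $r$. If $\Pp(V)$ and $\Pp(V')$ are K\"ahler deformation equivalent, then an automorphism of the complex Lie group $J$ sends $\Theta(V)$ to $\Theta(V')$.
\end{lem}

\begin{proof}
Let $\xi$ and $\xi'$ be the two tautological classes, and take $\phi$ and $\Phi$ from Proposition~\ref{invariance}. It suffices to show that $\phi(\xi)=\pm\xi'$, for then $\Phi(\theta(\xi))=\pm\theta(\xi')$. Note that $H^2(\,\cdot\,,\Z)$ is torsion free for both varieties.

If $B=Y$, then $c_1(\Pp(V))=r\xi$ by \eqref{relation}, and likewise for $V'$. As $\phi$ preserves $c_1$, we get $\phi(\xi)=\xi'$.

If $B=R$, we characterize $\pm\xi$ by the ring structure. Let $x=a\xi+b$ with $a\in\Z$ and $b\in H^2(R,\Z)$. Suppose that $x^r=0$ and $x^{r-1}\neq0$. Since $r-1>\dim R$, we have $a\neq0$. The coefficient of $\xi^{r-1}$ in $x^r$ is $ra^{r-1}b$, so $b=0$. Thus $\pm\xi$ are the only indivisible classes with $x^r=0$ and $x^{r-1}\neq0$. The same holds for $\pm\xi'$.
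\end{proof}

\begin{lem}\label{subgroup}
The set of all $\Theta(V)$, for $V$ topologically trivial of rank $r$, contains an infinite subgroup of $J$.
\end{lem}

\begin{proof}
Let $B=Y$, so that $J=J^2(Y)$. For $\gamma\in\CH^2(Y)_{\hom}$, Proposition~\ref{ranktwo} gives
\[
\Theta(V_\gamma\oplus\sO^{r-2})=-4\AJ(\gamma).
\]
These elements form a subgroup. It is infinite by Proposition~\ref{cycles}, since $J[4]$ is finite.

Let $B=R$, and let $\mathcal K$ be the kernel of $K_0(R)\to\Ktop(R)$. For $\kappa\in\mathcal K$, Theorem~\ref{bundles}(1) provides a bundle $E_\kappa$ of class $r[\sO]+\kappa$. As a topological bundle it is stably trivial of rank at least $\dim R$, hence trivial. The map $\kappa\mapsto\Theta(E_\kappa)$ is a homomorphism. This follows from the Whitney formula, because a product of two homologically trivial cycles has zero Abel--Jacobi image. We must show that the image of this homomorphism is infinite.

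Let $j:D\to R$ be the inclusion of the exceptional divisor and $p:D\to Y$ its projection. For $\gamma\in\CH^2(Y)_{\hom}$, put
\[
\kappa=j_*p^*\big([V_\gamma]-2[\sO_Y]\big).
\]
Pushforward by a closed embedding is compatible with topological $K$-theory \cite{AH}, so $\kappa\in\mathcal K$. The class $[V_\gamma]-2[\sO_Y]$ has rank zero and trivial determinant. It is therefore a combination of structure sheaves of curves and points, in which the curves add up to $-c_2(V_\gamma)=-4\gamma$. For a subvariety $W$ of codimension $q$, the Chern classes $c_i(\sO_W)$ vanish for $0<i<q$, and $c_q(\sO_W)=(-1)^{q-1}(q-1)!\,[W]$; see \cite[Example 15.3.1]{Fu}. It follows that
\[
c_3(\kappa)=-8\,j_*p^*\gamma .
\]
By the blow-up formula, $j_*p^*:J^2(Y)\to J^3(R)$ is an isomorphism. So the component of $\Theta(E_\kappa)$ in $J^3(R)$ takes infinitely many values, again by Proposition~\ref{cycles}.
\end{proof}

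By Lemmas~\ref{subgroup} and \ref{orbits}, there are topologically trivial bundles $V_1,V_2,\dotsc$ of rank $r$ such that the $\Theta(V_i)$ lie in pairwise different orbits of the automorphism group of $J$. By Lemma~\ref{compare}, the varieties $\Pp(V_i)$ have pairwise different deformation types. This completes the proof of Theorem~\ref{main}.

\end{document}
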